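\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{notation}[equation]{Notation}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\frM}{\mathfrak{M}}
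\newcommand{\prim}{\mathrm{prim}}

\begin{document}

\title[Varieties of $K3$ type]{On the period maps and automorphisms of varieties of $K3$ type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A projective variety with quotient singularities is of $K3$ type if its only nonzero Hodge numbers off the diagonal are $h^{n+1,n-1}=h^{n-1,n+1}=1$. We show that these varieties are constrained, in every dimension, by the class numbers of cyclotomic fields. The main result bounds the dimension of a type IV quotient which is a moduli space for them; the bound is $22$ when the discriminant group is cyclic. It also excludes the $20$-dimensional period space of hyper-K\"ahler fourfolds of $K3^{[2]}$ type of square $46$ and divisibility $2$. Moreover, we determine the roots of unity by which an automorphism of finite order can act on $H^{n+1,n-1}$. Their orders are those known from $K3$ surfaces together with $35$, $45$, $70$ and $90$, and the four new orders occur on weighted Fano hypersurfaces.
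\end{abstract}

\maketitle

\section*{Introduction}

A few remarkable families of varieties behave Hodge theoretically like $K3$ surfaces. Let us say that a projective variety with quotient singularities is \emph{of $K3$ type} if $h^{n+1,n-1}=h^{n-1,n+1}=1$ for some $n$, and all its other Hodge numbers $h^{p,q}$ with $p\neq q$ vanish. The basic example is the cubic fourfold. Its moduli space is an open subset of a locally symmetric variety of type IV \cite{Voisin}, which is also the period space of a locally complete family of hyper-K\"ahler fourfolds \cite{BD}. With such applications in mind, Laza, Pearlstein and Zhang \cite{LPZ} proposed to study weighted hypersurfaces of $K3$ type, and more generally ``numerical $K3$s'' (those varieties of $K3$ type which have the rational cohomology of a projective space outside the middle degree). They listed $17$ families of weighted fourfolds and uniformized one of them, the sextics in $\bP(1,2,2,2,2,3)$, by a type IV domain of dimension $14$. Many further examples have been found since (see \cite{FM}, \cite{BDFG} and the survey \cite{Fatighenti}).

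Two hopes lie behind this search. One is that varieties of $K3$ type might uniformize larger type IV quotients, and so point to new hyper-K\"ahler manifolds. The other is that every locally complete family of polarized hyper-K\"ahler manifolds might have a partner of $K3$ type, playing the role of the cubic fourfold. Since the dimension of the varieties is unrestricted, no list of examples can disprove either. In this paper we find an obstruction which does not depend on the dimension.

Let $L$ be an even lattice of signature $(2,d)$, and let $\ell(L)$ be the minimal number of generators of $L^*/L$. Denote by $\calD_L$ the associated type IV domain, by $O^+(L)$ the group of isometries preserving it, and by $\widetilde O^+(L)$ the subgroup acting trivially on $L^*/L$. The groups which appear in Torelli theorems lie between these two. A special role is played by the lattice
\[
L_0=U^{\oplus 2}\oplus E_8(-1)^{\oplus 2}\oplus\begin{pmatrix}-2&-1\\-1&-12\end{pmatrix}
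\]
of signature $(2,20)$ and discriminant $23$.

\begin{theorem}[= Theorem \ref{no model}]\label{mainthm1}
Let $\widetilde O^+(L)\subset\Gamma\subset O^+(L)$. Assume that $d\geq \ell(L)+22$ or, more generally, that $L$ contains $L_0$. Then no family of varieties of $K3$ type, of any dimension, has a dominant period map to $\calD_L/\Gamma$ whose general fiber is rationally connected, or is finite of cardinality prime to $23$.
\end{theorem}

The condition on the fibers is weaker than generic Torelli. It holds if the general fiber is a point, or an orbit of a connected linear algebraic group. Thus a birational identification of a moduli space of varieties of $K3$ type with $\calD_L/\Gamma$, as in \cite{Voisin} or \cite{LPZ}, forces $d\leq \ell(L)+21$. In particular $d\leq 22$ if the discriminant group is cyclic, and the modular variety of the lattice $II_{2,26}$ has no such interpretation. No assumption is made on the base of the family. By contrast, Ma's results \cite{Ma} on the Kodaira dimension of $\calD_L/\Gamma$ exclude, in large dimension, the families with a unirational base.

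The case $L=L_0$ shows that the second hope fails.

\begin{corollary}[= Corollary \ref{hk}]\label{maincor}
The conclusion of Theorem \ref{mainthm1} holds for the period space of hyper-K\"ahler fourfolds of $K3^{[2]}$ type with a polarization of square $46$ and divisibility $2$. It also holds for a $20$-dimensional family of polarized manifolds of $K3^{[k]}$ type whenever $k-1=a^2+ab+6b^2$ with $a,b$ coprime.
\end{corollary}

The obstruction is located at the orbifold points of $\calD_L/\Gamma$, so we are led to study automorphisms. Call the scalar by which an automorphism acts on $H^{n+1,n-1}$ its \emph{multiplier}. For automorphisms of finite order of projective $K3$ surfaces, the orders of the multipliers are exactly the integers $m\neq 60$ with $\varphi(m)\leq 20$ (Nikulin \cite{Nikulin_auto}, Machida and Oguiso \cite{MO}). The proof starts from $b_2=22$. No bound on the Betti numbers is available in our setting, but there is still a complete answer. Set
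\[
\frM=\{m \,|\, \varphi(m)\leq 20,\ m\neq 60\}\cup\{35,45,70,90\}.
\]
Equivalently, $m\in\frM$ if and only if $\bQ(\zeta_m)$ has class number one and $m\neq 60,84$.

\begin{theorem}[= Theorem \ref{multipliers}]\label{mainthm2}
There exists a variety of $K3$ type with an automorphism of finite order whose multiplier has order $m$ if and only if $m\in\frM$.
\end{theorem}

The four new orders have $\varphi(m)=24$, and we realize them on weighted Fano hypersurfaces in Section \ref{examples}. For instance, a very general hypersurface of degree $240$ in $\bP(15,25,43,48,80,120)$ is a rational fourfold of $K3$ type whose transcendental cohomology has rank $24$ (Proposition \ref{Z240}). This rank is too large for the second cohomology of a projective hyper-K\"ahler manifold of known deformation type.

To prove these results we differentiate the equivariant $\chi_y$-genus. The Lefschetz formula then places a first moment of the equivariant Hodge numbers of any variety in the group spanned by Stickelberger elements. For a variety of $K3$ type this moment generates the whole minus part of the group ring, and the index formula of Sinnott \cite{Sinnott} restricts $m$. The motivic nearby fiber of Denef and Loeser transfers the restriction from automorphisms to local monodromies. Finally, $L_0$ has an isometry of order $23$, found by Boissi\`ere, Camere, Mongardi and Sarti \cite{BCMS}, whereas $\bQ(\sqrt{-23})$ has class number $3$.

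\begin{remark}
The Lefschetz computation has well known precedents. For curves it is the Chevalley--Weil formula. Ewing \cite{Ewing} found the relative class number as an index in the theory of equivariant signatures, and identities close to ours underlie the work of Maillot and R\"ossler \cite{MR} and of Fres\'an \cite{Fresan} on the Gross--Deligne conjecture. What we exploit is the integrality of the coefficients.
\end{remark}

\begin{remark}
Let us state the limits of our results. Some authors let a ``Fano variety of $K3$ type'' have further transcendental cohomology (cf.\ \cite{Fatighenti}), and we do not exclude such varieties. Nor do we exclude families over covers of $\calD_L/\Gamma$ of degree divisible by $23$. We do not know whether the transcendental rank of all varieties of $K3$ type is bounded, or whether the four new orders occur on smooth varieties.
\end{remark}

\section{Equivariant Hodge numbers and the Stickelberger ideal}\label{stickelberger}

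In this section we establish an integrality property for the Hodge numbers of an automorphism, and then of a degeneration. Afterwards we determine when this property is compatible with a Hodge structure of $K3$ type. Varieties are complex and quasi-projective unless another field is mentioned.

\begin{notation}
Let $m\geq 3$.
\begin{itemize}
\item $B(x)=x-\lfloor x\rfloor-\frac12$ for $x\in\bQ\setminus\bZ$, and $B(x)=0$ for $x\in\bZ$.
\item $\beta_c$ (for $c\in\bZ/m\bZ$): the function $j\mapsto B(cj/m)$ on $(\bZ/m\bZ)^*$. Note that $\beta_{-c}=-\beta_c$.
\item $\calS_m$: the $\bZ$-span of the functions $\beta_c$.
\item $\varepsilon_m$: the function on $(\bZ/m\bZ)^*$ with $\varepsilon_m(\pm1)=\pm1$ which vanishes elsewhere.
\item For a mixed Hodge structure $H$ with an automorphism of finite order, and a root of unity $\zeta$, we let $H^{p,q}_\zeta$ be the $\zeta$-eigenspace in the $(p,q)$-part of $\mathrm{Gr}^W_{p+q}H$ and put
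\[
\delta(H,\zeta)=\sum_{p,q}\frac{p-q}{2}\dim H^{p,q}_\zeta.
\]
\item $\delta(X,\zeta)=\sum_k(-1)^k\delta(H^k_c(X),\zeta)$ for a variety $X$ with an automorphism of finite order.
\end{itemize}
\end{notation}

The invariant $\delta$ is additive in exact sequences and is unchanged by Tate twists.

\begin{proposition}\label{automorphism}
Let $g$ be an automorphism of finite order of a variety $X$, and let $\zeta$ be a primitive $m$-th root of unity. Then the function $j\mapsto\delta(X,\zeta^j)$ belongs to $\calS_m$.
\end{proposition}

\begin{proof}
Let $G$ be the group generated by $g$. If $m$ does not divide $|G|$, the function is zero. Otherwise let $\chi$ be the character of $G$ with $\chi(g)=\zeta$. For a closed $G$-stable subvariety $X'$ one has $\delta(X,\cdot)=\delta(X',\cdot)+\delta(X\setminus X',\cdot)$. By equivariant compactification, equivariant resolution and induction on the dimension, we may assume that $X$ is smooth, projective and of pure dimension $r$.

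Let $s\in G$. The holomorphic Lefschetz formula \cite{AS} reads
\[
\sum_{p,q}(-1)^{p+q}y^p\operatorname{tr}(s^*|H^{p,q})
=\sum_F\int_F\prod_i\frac{x_i(1-ye^{-x_i})}{1-e^{-x_i}}\prod_l\frac{1-y\lambda_le^{-u_l}}{1-\lambda_le^{-u_l}}.
\]
Here $F$ runs over the components of the fixed locus of $s$, the $x_i$ are the Chern roots of $F$, and the $u_l$ are the Chern roots of its normal bundle, on which $ds$ has eigenvalues $\lambda_l$. At $y=1$ the factors of the two products equal $x_i$ and $1$. Their derivatives at $y=1$ are $-1+\frac{x_i}{2}+\cdots$ and $\frac{\lambda_l}{\lambda_l-1}+\cdots$, where the dots denote terms of higher degree. Hence the derivative of the integral is
\[
e(F)\Big(\frac{\dim F}{2}+\sum_l\frac{\lambda_l}{\lambda_l-1}\Big)=e(F)\Big(\frac r2+\sum_l\kappa(\lambda_l)\Big),
\qquad \kappa(\lambda)=\frac{\lambda+1}{2(\lambda-1)},
\]
where $e$ is the Euler characteristic. Now subtract $\frac r2$ times the formula at $y=1$. On the left this produces the coefficient $p-\frac r2=\frac{p-q}2+\frac{p+q-r}2$. The second summand contributes nothing, because $H^k(X)\cong H^{2r-k}(X)$ as representations of $G$ by hard Lefschetz. We obtain
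\begin{equation}\label{trace}
\sum_{p,q}(-1)^{p+q}\,\frac{p-q}2\operatorname{tr}(s^*|H^{p,q})=\sum_Fe(F)\sum_l\kappa(\lambda_l).
\end{equation}

Put $\kappa(1)=0$. Partition $X$ into finitely many $G$-stable locally closed subsets $X_\alpha$ according to the stabilizer $G_\alpha$ of a point and the characters $\psi_{\alpha,1},\dots,\psi_{\alpha,r}$ of $G_\alpha$ on its tangent space. The group $G/G_\alpha$ acts freely on $X_\alpha$, so the right hand side of (\ref{trace}) equals
\[
\sum_{\alpha\,:\,s\in G_\alpha}[G:G_\alpha]\,e(X_\alpha/G)\sum_{l=1}^r\kappa(\psi_{\alpha,l}(s)).
\]
Multiplying (\ref{trace}) by $\chi(s)^{-j}$ and averaging over $G$, we get
\begin{equation}\label{average}
\delta(X,\zeta^j)=\sum_\alpha e(X_\alpha/G)\sum_{l=1}^r\frac1{|G_\alpha|}\sum_{s\in G_\alpha}\chi(s)^{-j}\kappa(\psi_{\alpha,l}(s)).
\end{equation}

Fix $\psi=\psi_{\alpha,l}$ and let $k$ be its order. Every $k$-th root of unity $\lambda$ satisfies $\kappa(\lambda)=\sum_{a\in\bZ/k\bZ}B(a/k)\lambda^a$. So the innermost average in (\ref{average}) is $B(a/k)$ if $\chi^j|_{G_\alpha}=\psi^a$, and is zero if $\chi^j|_{G_\alpha}$ is not a power of $\psi$. As $j$ is prime to $m$, which case occurs does not depend on $j$. In the first case write $\chi|_{G_\alpha}=\psi^a$. Then $\psi^{am}=1$, so $c=am/k$ is an integer, and the average is $B(aj/k)=\beta_c(j)$. Since the numbers $e(X_\alpha/G)$ are integers, the proposition follows.
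\end{proof}

Next let $C$ be a smooth curve, let $0\in C$, and let $\pi:\calX\to C\setminus\{0\}$ be a projective morphism whose fibers have quotient singularities. On a punctured neighborhood of $0$ the sheaves $R^k\pi_*\bQ$ are polarizable variations of pure Hodge structure. For such a variation $\bV$ we write $\bV_{\lim}$ for the limit mixed Hodge structure at $0$, equipped with the semisimple part of the monodromy.

\begin{proposition}\label{degeneration}
Let $\zeta$ be a primitive $m$-th root of unity. Then the function $j\mapsto\sum_k(-1)^k\delta((R^k\pi_*\bQ)_{\lim},\zeta^j)$ belongs to $\calS_m$.
\end{proposition}

\begin{proof}
Any variety $Y$ over the function field $\bC(C)$ spreads out to a family $\rho$ over a dense open subset of $C$, on which the sheaves $R^k\rho_!\bQ$ are graded-polarizable variations of mixed Hodge structure. Define
\[
\delta_0(Y,\zeta)=\sum_{k,w}(-1)^k\delta\big((\mathrm{Gr}^W_wR^k\rho_!\bQ)_{\lim},\zeta\big).
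\]
The long exact sequence of compactly supported cohomology shows that $\delta_0$ is additive for the decomposition into a closed subvariety and its complement. By resolution of singularities over $\bC(C)$, it therefore suffices to prove that $j\mapsto\delta_0(Y,\zeta^j)$ lies in $\calS_m$ when $Y$ is smooth and projective.

Choose a regular projective model of $Y$ whose fiber over $0$ is a simple normal crossing divisor $\sum N_iE_i$. For a nonempty set $I$ of indices, let $E_I^\circ$ be the set of points lying on exactly the components $E_i$ with $i\in I$. By the theorem of Denef and Loeser (\cite[\S3.5]{DL}, see also \cite[\S3]{GLM}), there are \'etale cyclic covers $\widetilde E_I^\circ\to E_I^\circ$ such that
\[
\sum_k(-1)^k[(R^k\rho_*\bQ)_{\lim}]=\sum_{I}(1-[\bQ(-1)])^{|I|-1}\sum_k(-1)^k[H^k_c(\widetilde E_I^\circ)]
\]
in the Grothendieck ring of Hodge structures with an automorphism of finite order. On the right the automorphism is induced by a deck transformation. Since $\delta$ ignores Tate twists, we get $\delta_0(Y,\cdot)=\sum_i\delta(\widetilde E_{\{i\}}^\circ,\cdot)$, and Proposition \ref{automorphism} applies.
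\end{proof}

We now come to the arithmetic input.

\begin{lemma}\label{class number}
Let $m\geq3$. Then $\varepsilon_m\in\calS_m$ if and only if $m\in\frM$.
\end{lemma}

\begin{proof}
Suppose first that $m=2m'$ with $m'$ odd, and identify $(\bZ/m\bZ)^*$ with $(\bZ/m'\bZ)^*$. The identity $B(x+\frac12)=B(2x)-B(x)$ gives $\calS_m=\calS_{m'}$. Also, $m\in\frM$ if and only if $m'\in\frM$. So we may assume that $m\not\equiv2\pmod 4$.

Identify a function $f$ on $(\bZ/m\bZ)^*$ with the element $\sum_jf(j)\sigma_j^{-1}$ of the rational group ring of $\mathrm{Gal}(\bQ(\zeta_m)/\bQ)$. The integer-valued functions form the integral group ring $R$, and the odd ones among them form the ideal $R^-$ generated by $\varepsilon_m$. The Stickelberger ideal $S$ is the intersection of $R$ with the $\bZ$-span of the functions $\beta_c+\frac12$, $c\neq0$. Put $S^-=S\cap R^-$.

We claim that $S^-=\calS_m\cap R$. A function $\sum_{c\neq0}n_c(\beta_c+\frac12)$ is odd exactly when $\sum n_c=0$, and this gives one inclusion. Conversely, let $f=\sum_{c\neq0}n_c\beta_c$ be integer-valued. The relation $\beta_1+\beta_{-1}=0$ allows us to change $\sum n_c$ by any even number. If $m$ is even, the relation $\beta_{m/2}=0$ allows us to change its parity as well. If $m$ is odd, then $\sum n_c$ is already even, because the values of $\beta_c+\frac12$ have odd denominators. In both cases we can arrange that $\sum n_c=0$, so $f\in S^-$.

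As $S^-$ is an ideal, it follows that $\varepsilon_m\in\calS_m$ if and only if $S^-=R^-$. Sinnott \cite{Sinnott}, extending a theorem of Iwasawa, proved that
\[
[R^-:S^-]=2^ah_m^-.
\]
Here $h_m^-$ is the relative class number of $\bQ(\zeta_m)$, while $a=0$ if $m$ is a prime power and $a=2^{t-2}-1$ if $m$ has $t\geq2$ prime divisors. By Masley and Montgomery \cite{MM} (see also \cite[Chap.~11]{Washington}), $h_m^-=1$ if and only if $\varphi(m)\leq20$ or $m\in\{35,45,84\}$, and these are also the cases of class number one. Among these $m\not\equiv2\pmod4$, only $60$ and $84$ have more than two prime divisors.
\end{proof}

\begin{remark}\label{twentythree}
Theorem \ref{mainthm1} uses only the cases $m=23$ and $m=46$, which can be checked by hand. The squares modulo $23$ in $\{1,\dots,22\}$ add up to $92$, and the other residues add up to $161$. Hence $\sum_j\left(\frac j{23}\right)\beta_c(j)=-3\left(\frac c{23}\right)$ is divisible by $3$ for all $c$, whereas $\sum_j\left(\frac j{23}\right)\varepsilon_{23}(j)=2$.
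\end{remark}

\section{The multipliers of varieties of $K3$ type}\label{section multipliers}

We apply Section \ref{stickelberger} to varieties of $K3$ type, and use quotients of Fermat hypersurfaces to show that the resulting condition is sharp. Recall that the rational cohomology of a projective variety with quotient singularities is pure. The \emph{transcendental cohomology} of a variety of $K3$ type is the smallest rational Hodge substructure of $H^{2n}$ whose complexification contains $H^{n+1,n-1}$.

\begin{theorem}\label{multipliers}
There exists a variety of $K3$ type with an automorphism of finite order whose multiplier has order $m$ if and only if $m\in\frM$. In that case the variety can be chosen to be a numerical $K3$.
\end{theorem}

\begin{proof}
The orders $1$ and $2$ are obtained by taking powers of an example with $m=4$, so let $m\geq3$. If the multiplier is a primitive $m$-th root of unity $\zeta$, then the automorphism acts on $H^{n-1,n+1}$ by $\zeta^{-1}$. No other Hodge component contributes to $\delta$, so $\delta(X,\zeta^j)=\varepsilon_m(j)$. Proposition \ref{automorphism} and Lemma \ref{class number} give $m\in\frM$.

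Conversely, let $m\in\frM$. By Lemma \ref{class number} and the relation $\beta_{-c}=-\beta_c$, we can write
\[
\varepsilon_m=\beta_{c_1}+\dots+\beta_{c_N}\qquad\text{with all }c_i\neq0.
\]
If $m$ is odd, then $N$ is even, as we saw in the proof of the lemma. If $m$ is even, we make $N$ even by appending $m/2$ when necessary. We further append the pair $(1,-1)$, and the pair $(m/l,-m/l)$ for each prime $l$ dividing $m$. This does not change the sum. Write $N=2n+2$ and let $\langle\,\cdot\,\rangle$ denote the fractional part. For $j$ prime to $m$ we have
\begin{equation}\label{age}
\sum_i\langle jc_i/m\rangle=n+1+\varepsilon_m(j).
\end{equation}
In particular $\sum c_i=0$ in $\bZ/m\bZ$. Thus $c=(c_1,\dots,c_N)$ is a character of order $m$ of the group $A=\mu_m^N/\mu_m$.

This group acts on the Fermat hypersurface $V\subset\bP^{2n+1}$ of degree $m$. The space $H^{2n}_{\prim}(V,\bC)$ is a direct sum of eigenlines, one for each character $a=(a_1,\dots,a_N)$ of $A$ with all $a_i\neq0$. The line of $a$ has Hodge type $(2n-q,q)$, where $q+1=\sum\langle a_i/m\rangle$ (see \cite{Shioda}). Set $X=V/\ker(c)$. Its cohomology consists of the powers of the hyperplane class and of the lines of those multiples $jc$ which have no zero entry. Because of the entries $m/l$, these are exactly the multiples with $j$ prime to $m$. By (\ref{age}) the line of $jc$ has type $(n-\varepsilon_m(j),n+\varepsilon_m(j))$. Hence $X$ is a numerical $K3$, and a generator of $A/\ker(c)\cong\mu_m$ has a multiplier of order $m$.
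\end{proof}

\begin{remark}
For $K3$ surfaces the argument gives a proof of the exclusion of $m=60$ in \cite{MO} which needs no classification of fixed loci. The cause of the exception is the power of $2$ in Sinnott's formula.
\end{remark}

The same restriction holds for local monodromies. This is the form needed in Section \ref{period maps}.

\begin{proposition}\label{monodromy}
Let $\pi:\calX\to C\setminus\{0\}$ be a projective family of varieties of $K3$ type, and let $\bV\subset R^{2n}\pi_*\bQ$ be a subvariation containing $H^{n+1,n-1}$. Suppose that the monodromy of $\bV$ around $0$ has finite order. Then it acts on the limit of the line $H^{n+1,n-1}$ by a root of unity whose order belongs to $\frM$.
\end{proposition}

\begin{proof}
Let $\zeta$ be this root of unity. We may assume that its order $m$ is at least $3$. Since the monodromy is finite, $\bV_{\lim}$ is pure and has the Hodge numbers of $\bV$. Hence $\delta(\bV_{\lim},\zeta^j)=\varepsilon_m(j)$. Each of the variations $R^{2n}\pi_*\bQ/\bV$ and $R^k\pi_*\bQ$, $k\neq2n$, is zero or of a single type $(p,p)$. They have finite monodromy and limits of the same type, so they do not contribute to $\delta$. We conclude by Proposition \ref{degeneration} and Lemma \ref{class number}.
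\end{proof}

\section{Weighted hypersurfaces with the new multipliers}\label{examples}

The orders $35$, $45$, $70$ and $90$ already occur among the weighted hypersurfaces considered in \cite[Appendix A]{LPZ}. Our equations contain chains of monomials, in the spirit of Koll\'ar's hypersurfaces with small cohomology \cite{Kollar}.

We use two standard facts. Let $Z=(f=0)\subset\bP(w_0,\dots,w_{2n+1})$ be quasi-smooth of degree $D$, and let $R(f)$ be the Jacobian ring. First, $Z$ has the rational cohomology of $\bP^{2n}$ outside the middle degree, and the residues of the forms $P\,\Omega/f^{q+1}$ give isomorphisms
\begin{equation}\label{residue}
R(f)_{(q+1)D-\sum w_i}\cong H^{2n-q,q}_{\prim}(Z)
\end{equation}
(see \cite{Dolgachev}). A diagonal transformation multiplies $\Omega$ by its determinant. Second, $\dim H^{2n}_{\prim}(Z)$ is the multiplicity of the eigenvalue $1$ of the Milnor monodromy of $f$. Write $D/w_i=a_i/b_i$ in lowest terms, and let $\Lambda_a$ be the formal sum of the $a$-th roots of unity. By Milnor and Orlik \cite{MilnorOrlik}, the formal sum of the eigenvalues is $\prod_i(\Lambda_{a_i}/b_i-1)$, where $\Lambda_a\Lambda_b=\gcd(a,b)\Lambda_{\mathrm{lcm}(a,b)}$.

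\begin{proposition}\label{Z240}
Every quasi-smooth hypersurface of degree $240$ in the space $\bP(15,25,43,48,80,120)$ is a rational Fano fourfold of $K3$ type, with primitive Hodge numbers $[0,1,22,1,0]$. One of them has an automorphism whose multiplier has order $90$. The period map of the family is not constant, and the transcendental cohomology of a very general member has rank $24$.
\end{proposition}

\begin{proof}
Call the coordinates $s,t,v,z,x,y$ in the given order, and consider
\[
f=s^{16}+st^9+tv^5+z^5+x^3+y^2.
\]
Its partial derivatives vanish simultaneously only at the origin. The weights add up to $331>240$, so the hypersurfaces are Fano and $h^{4,0}=0$. By (\ref{residue}) we have $H^{3,1}\cong R(f)_{149}$. Reducing modulo $5$, we see that a monomial of degree $149$ has total degree $3$ in $v,z$. The remaining factor has degree $20$, $15$, $10$ or $5$, so the only such monomial is $sv^2z$. The Jacobian ideal is zero in degree $149$. Hence $h^{3,1}=1$.

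The monodromy eigenvalues of the $E_8$ singularity $z^5+x^3+y^2$ are the eight primitive $30$-th roots of unity. Those of $s^{16}+st^9+tv^5$ are given by
\[
(\Lambda_{16}-1)(\tfrac15\Lambda_{48}-1)(\tfrac1{43}\Lambda_{240}-1)=3\Lambda_{240}-3\Lambda_{48}+\Lambda_{16}-1,
\]
which contains each primitive $30$-th root three times. Thus $\dim H^4_{\prim}=24$.

The transformation
\[
(s,t,v,z,x,y)\mapsto(s,\,\zeta_9t,\,\zeta_9^7v,\,\zeta_5z,\,x,\,-y)
\]
preserves $f$. It multiplies $sv^2z\,\Omega$ by $-\zeta_9^{4}\zeta_5^2$, which has order $90$. So the transcendental cohomology of $(f=0)$ has rank at least $\varphi(90)=24$, and there are no nonzero primitive Hodge classes. The same is then true for a very general member.

The derivative of the period map in the direction $s^{11}t^3$ sends $sv^2z$ to $s^{12}t^3v^2z$. This monomial is not divisible by any monomial occurring in a partial derivative of $f$, so it is nonzero in $R(f)$.

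Finally, every monomial of degree $240$ has total degree $0$ or $5$ in $v,z$. After the substitution $z=uv$, where $u$ has weight $5$, the equation of any quasi-smooth member expresses $v^5$ as a rational function of $s,t,u,x,y$. The weights of these five variables are divisible by $5$, so a Laurent monomial of degree zero involves $v$ only through $v^5$. The hypersurface is therefore birational to $\bP(15,25,5,80,120)$.
\end{proof}

\begin{proposition}\label{Z1995}
The hypersurface of degree $1995$ in $\bP(665,70,275,344,399,285)$ defined by
\[
f=z_0^3+z_0z_1^{19}+z_1z_2^7+z_2z_3^5+z_4^5+z_5^7
\]
is a quasi-smooth Fano fourfold of $K3$ type. It has an automorphism whose multiplier has order $35$.
\end{proposition}

\begin{proof}
Quasi-smoothness is checked as before. The weights add up to $2038$, so $h^{4,0}=0$ and $H^{3,1}\cong R(f)_{1952}$. Reducing modulo $5$, we see that a monomial of degree $1952$ has total degree $3$ in $z_3,z_4$. The degree of the remaining factor, divided by $5$, is $184$, $173$, $162$ or $151$. It must be a sum of terms equal to $133$, $14$, $55$ or $57$. The only solution is $184=5\cdot14+2\cdot57$, which gives the monomial $z_1^5z_3^3z_5^2$.

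Since there is just one monomial of degree $1952$, no nonzero multiple of a binomial has this degree. The partial derivatives which are not binomials are $z_2z_3^4$, $z_4^4$ and $z_5^6$ up to constants, and they do not divide our monomial. Hence $h^{3,1}=1$. The automorphism $(z_4,z_5)\mapsto(\zeta_5z_4,\zeta_7z_5)$ has multiplier $\zeta_5\zeta_7^3$.
\end{proof}

\begin{remark}
The square of the automorphism in Proposition \ref{Z240} gives the order $45$. For the order $70$, double the weights in Proposition \ref{Z1995} and add $z_6^2+z_7^2$ to the equation. The Jacobian ring is unchanged, so we get a Fano sixfold of $K3$ type, on which $z_6\mapsto-z_6$ has multiplier $-1$.
\end{remark}

\section{An obstruction for period maps}\label{period maps}

In this section we prove the main theorem. We first find an element of order $23$ in the arithmetic group, and then realize it as the local monodromy along a curve in general position.

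Let $L$ be an even lattice of signature $(2,d)$ with $d\geq1$. The domain $\calD_L$ is one of the two components of
\[
\{\omega\in\bP(L\otimes\bC)\,|\,\omega\cdot\omega=0,\ \omega\cdot\bar\omega>0\}.
\]
For a subgroup $\Gamma\subset O^+(L)$ of finite index, $\calF=\calD_L/\Gamma$ is a quasi-projective variety.

\begin{definition}
Let $\pi:\calX\to M$ be a projective family of varieties of $K3$ type over a smooth irreducible variety, and assume (after shrinking $M$) that the $R^k\pi_*\bQ$ are variations of Hodge structure. Let $\bL$ be a variation of Hodge structure on $M$ with Hodge numbers $[1,d,1]$, with fiber the lattice $L$, with periods in $\calD_L$ and with monodromy in $\Gamma$. Suppose that $\bL\otimes\bQ$ is isomorphic to a subvariation of $R^{2n}\pi_*\bQ(n-1)$. We then call the classifying map $\calP:M\to\calF$ of $\bL$ a \emph{period map} of the family. It is algebraic by Borel's theorem.
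\end{definition}

\begin{lemma}\label{contains}
If $d\geq\ell(L)+22$, then $L$ contains a sublattice isomorphic to $L_0$.
\end{lemma}

\begin{proof}
Let $q_L$ and $q_{L_0}$ be the discriminant quadratic forms. The form $q_L\oplus(-q_{L_0})$ has signature $(2-d)+18=-(d-20)$ modulo $8$, and its group is generated by $\ell(L)+1<d-20$ elements. By \cite[Cor.~1.10.2]{Nikulin_lattice} it is the discriminant form of an even negative definite lattice $K$ of rank $d-20$. Gluing $L_0$ and $K$ along the diagonal of $q_{L_0}\oplus(-q_{L_0})$ gives an even overlattice of $L_0\oplus K$ with signature $(2,d)$ and discriminant form $q_L$. An even indefinite lattice of rank at least $\ell(L)+2$ is determined by these invariants \cite[Cor.~1.13.3]{Nikulin_lattice}. So the overlattice is isomorphic to $L$.
\end{proof}

\begin{lemma}\label{order23}
If $L$ contains $L_0$, then there are an element $g\in\widetilde O^+(L)$ of order $23$ and a point $\omega_0\in\calD_L$ such that $g$ acts on the line $\omega_0$ by a primitive $23$-rd root of unity.
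\end{lemma}

\begin{proof}
By \cite{BCMS}, the lattice $L_0$ has an isometry $g_0$ of order $23$. Since $L_0$ has rank $22$, each primitive $23$-rd root of unity is a simple eigenvalue of $g_0$. So $L_0\otimes\bR$ is an orthogonal sum of eleven invariant definite planes, exactly one of which is positive. The complexification of that plane contains two isotropic eigenlines. One of them is a point $\omega_0\in\calD_L$.

The group $L_0^*/L_0\cong\bZ/23\bZ$ has no automorphism of order $23$, so $(g_0-1)L_0^*\subset L_0$. Let $g$ be the isometry of $L\otimes\bQ$ which is $g_0$ on $L_0$ and the identity on $L_0^\perp$. The orthogonal projection of $L^*$ to $L_0\otimes\bQ$ lies in $L_0^*$. Therefore $(g-1)L^*\subset L_0\subset L$. This shows that $g$ preserves $L$ and acts trivially on $L^*/L$. As $g$ fixes $\omega_0$, it preserves $\calD_L$.
\end{proof}

A family need not have a fiber with period $\omega_0$. We therefore approach $\omega_0$ from the general point of $\calF$.

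\begin{lemma}\label{curve}
Let $g\in\Gamma$ have finite order $N$ and fix $\omega_0\in\calD_L$, and put $\xi=e^{2\pi i/N}$. Let $\calF^\circ\subset\calF$ be a dense Zariski open subset. Then there exist a smooth curve $C$, a point $0\in C$ and a morphism $\phi:C\to\calF$ with the following properties.
\begin{enumerate}
\item $\phi(C\setminus\{0\})\subset\calF^\circ$.
\item For a local coordinate $t$ at $0$ and $t=\tau^N$, the map $\phi$ lifts to a holomorphic map $\widetilde\phi$ from a small $\tau$-disk to $\calD_L$, with $\widetilde\phi(0)=\omega_0$ and $\widetilde\phi(\xi\tau)=g\widetilde\phi(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index. The variety $\calF'=\calD_L/\Gamma'$ is smooth and quasi-projective, and $g$ acts on it algebraically, fixing the image $x_0$ of $\omega_0$. Take a $g$-stable affine neighborhood $W$ of $x_0$. Lift a basis of eigenvectors of the cotangent space at $x_0$ to regular functions $u_1,\dots,u_d$ on $W$ with
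\[
u_i(x_0)=0,\qquad u_i\circ g=\xi^{a_i}u_i,\qquad 1\leq a_i\leq N.
\]
After shrinking $W$, the map $u=(u_1,\dots,u_d):W\to\bA^d$ is \'etale. The points of $W$ lying over $\calF\setminus\calF^\circ$ are mapped by $u$ into a proper closed subset $E\subset\bA^d$. Choose $c\in\bA^d\setminus E$ and set
\[
C'=\{(\tau,x)\in\bA^1\times W\,|\,u_i(x)=c_i\tau^{a_i}\text{ for all }i\}.
\]
This curve is \'etale over $\bA^1$. The automorphism $(\tau,x)\mapsto(\xi\tau,gx)$ preserves it and fixes $(0,x_0)$. Let $C$ be the quotient of the connected component of $(0,x_0)$ by this automorphism. The projection to $W$ induces $\phi:C\to\calF$, and $t=\tau^N$ is a local coordinate at the image $0$ of $(0,x_0)$.

The point $(c_i\tau^{a_i})_i$ lies outside $E$ for $\tau=1$, hence for all but finitely many $\tau$. So (1) holds once we remove finitely many points from $C$. Property (2) holds because $\calD_L\to\calF'$ is a $g$-equivariant local isomorphism at $\omega_0$.
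\end{proof}

\begin{theorem}\label{no model}
Let $\widetilde O^+(L)\subset\Gamma\subset O^+(L)$. Assume that $d\geq\ell(L)+22$ or, more generally, that $L$ contains $L_0$. Then no family of varieties of $K3$ type has a dominant period map $\calP:M\to\calD_L/\Gamma$ whose general fiber is rationally connected, or is finite of cardinality prime to $23$.
\end{theorem}

Here a quasi-projective variety is called rationally connected if it is irreducible and has a rationally connected smooth projective model.

\begin{proof}
Suppose that there is such a family $\calX\to M$. Lemmas \ref{contains} and \ref{order23} provide $g\in\Gamma$ of order $23$ and a point $\omega_0$. Choose a dense Zariski open subset $\calF^\circ\subset\calF$ such that $\calP$ is smooth over $\calF^\circ$, all its fibers over $\calF^\circ$ are as in the statement, and the points of $\calD_L$ over $\calF^\circ$ have stabilizers contained in $\{\pm1\}$. In the case of finite fibers we also require $\calP$ to be finite over $\calF^\circ$. Let $\phi:C\to\calF$ be the curve of Lemma \ref{curve}.

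We claim that there are a smooth curve $C_1$, a point $0\in C_1$, and a morphism $(C_1,0)\to(C,0)$ with ramification index $e$ prime to $23$ at $0$, such that the induced map $C_1\setminus\{0\}\to\calF$ lifts to $M$. If the fibers are finite, then $M\times_\calF(C\setminus\{0\})$ is a finite \'etale cover of $C\setminus\{0\}$ of degree prime to $23$. This degree is the sum of the ramification indices of the branches over $0$, so one of these branches will do. If the fibers are rationally connected, take a smooth projective model of $M\times_\calF(C\setminus\{0\})$ over the completion of $C$. It has a section by the theorem of Graber, Harris and Starr \cite{GHS}, and its sections are then Zariski dense \cite{KMM}. Some section therefore meets any given dense open subset, and we can take $e=1$. This proves the claim.

Pull back $\calX$ and $\bL$ to $C_1\setminus\{0\}$, and let $\gamma\in\Gamma$ be the monodromy of $\bL$ around $0$. Choose a local coordinate $t_1$ on $C_1$ with $t=t_1^e$, and write $t_1=\exp(2\pi iz)$. The periods of $\bL$ define a holomorphic map $z\mapsto\omega(z)\in\calD_L$ with $\omega(z+1)=\gamma\omega(z)$. Both this map and $z\mapsto\widetilde\phi(\exp(2\pi iez/23))$ lift the same map to $\calF^\circ$, over which $\calD_L\to\calF$ is a Galois covering. After changing the marking by an element of $\Gamma$, we therefore have
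\[
\omega(z)=\widetilde\phi(\exp(2\pi iez/23)).
\]
It follows that $\gamma\omega(z)=g^e\omega(z)$, and the condition on the stabilizers gives $\gamma=\pm g^e$. Moreover, $\omega(z)$ tends to $\omega_0$ as $\operatorname{Im}z\to\infty$.

Thus the local monodromy is finite, and it acts on the limit of $H^{n+1,n-1}$ by a root of unity of order $23$ or $46$. Neither number belongs to $\frM$. This contradicts Proposition \ref{monodromy}.
\end{proof}

\begin{corollary}\label{hk}
Let $k-1=a^2+ab+6b^2$ with $a,b$ coprime. There is a $20$-dimensional component of the moduli space of polarized hyper-K\"ahler manifolds of $K3^{[k]}$ type whose period space satisfies the conclusion of Theorem \ref{no model}. For $k=2$ the polarization has square $46$ and divisibility $2$.
\end{corollary}

\begin{proof}
Let $P$ be the positive definite lattice with Gram matrix $\left(\begin{smallmatrix}2&1\\1&12\end{smallmatrix}\right)$. Its discriminant form is $-q_{L_0}$. Hence $P$ and $L_0$ are orthogonal complements of each other in the Mukai lattice $U^{\oplus4}\oplus E_8(-1)^{\oplus2}$. The vector $v=(a,b)\in P$ is primitive of square $2k-2$, so $v^\perp$ is the second cohomology lattice of a manifold of $K3^{[k]}$ type. Let $h$ generate $v^\perp\cap P$. Then $h^2>0$, and the orthogonal complement of $h$ in $v^\perp$ is $L_0$. For $v=(1,0)$ we have $h=(-1,2)$, which has square $46$ and divisibility $2$ in $v^\perp$.

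By the Torelli theorem of Verbitsky and Markman (see \cite{Markman}), the corresponding component of the polarized moduli space is a dense open subset of $\calD_{L_0}/\Gamma$, where $\Gamma$ is induced by the monodromy operators fixing $h$. The monodromy group consists of the orientation preserving isometries of $v^\perp$ which act by $\pm1$ on its discriminant group \cite[\S9]{Markman}. An element of $\widetilde O^+(L_0)$ extends to such an isometry fixing $h$, by the argument in the proof of Lemma \ref{order23}. Hence $\Gamma\supset\widetilde O^+(L_0)$, and Theorem \ref{no model} applies.
\end{proof}

\end{document}
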